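\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Annihilation of two colliding solitons at every speed for the planar mass critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the outcome of the head-on collision of two equal solitons with opposite phases for
\[
iu_t+\Delta u+|u|^qu=0\quad\text{in }\R\times\R^2 .
\]
In the mass critical case $q=2$ we prove that, for every nonzero relative speed, the solution which is a pure two-soliton at $t=-\infty$ is global and scatters as $t\to+\infty$. Thus both solitons are converted entirely into radiation, however slowly they collide. For speeds in a compact interval the same happens when $q<2$ is close to $2$, although each soliton is then orbitally stable. The proof combines energy estimates based on the sharp Gagliardo-Nirenberg inequality with an analysis of the exponential tails of the solution.
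\end{abstract}

\section{Introduction}

This paper concerns the collision of two solitons for the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iu_t+\Delta u+|u|^qu=0,\qquad t\in\R,\quad z=(x,y)\in\R^2,
\end{equation}
where $1<q\le2$. The case $q=2$, which describes laser beams in a Kerr medium and planar attractive condensates, is mass critical. The equation is locally well posed in
\[
\Sigma:=\{v\in H^1(\R^2):\ |z|v\in L^2(\R^2)\},
\]
and it conserves the mass $\|u\|_2^2$ and the energy
\[
E_q(u):=\int_{\R^2}\Big(|\nabla u|^2-\frac{2}{q+2}|u|^{q+2}\Big)dz ,
\]
see \cite{ca}. We say that a solution {\em scatters} if it exists for all large $t$ and $e^{-it\Delta}u(t)$ converges in $\Sigma$ as $t\to+\infty$.

Let $Q_q$ be the unique positive radial $H^1$ solution of $\Delta Q_q-Q_q+Q_q^{q+1}=0$, see \cite{GNN,K}. For $k>0$, the solitons
\[
R_q^\pm(t,z):=Q_q(x\mp2kt,y)\,e^{\pm ikx+i(1-k^2)t}
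\]
solve (\ref{nls}) and travel with velocities $\pm2k$. They are orbitally stable if $q<2$. Set $R_q:=R_q^+-R_q^-$. By an {\em odd two-soliton} we mean a maximal solution $u\in C((-\infty,T);\Sigma)$ of (\ref{nls}) which is odd in $x$ and satisfies, for some $\gamma>0$,
\begin{equation}\label{in}
\|u(t)-R_q(t)\|_\Sigma=O(e^{\gamma t})\quad\text{as }t\to-\infty .
\end{equation}
We drop the index $q$ when $q=2$, and we write $a^*:=\|Q\|_2^2$. The letters $c$ and $C$ stand for positive constants whose values may change.

Multi-solitons were constructed by Merle \cite{M90} for the critical power and by Martel and Merle \cite{MM06} for subcritical powers. For their uniqueness we refer to \cite{CSZ,CF}. These results describe the solution only before the solitons meet. What happens afterwards is a largely open problem for non-integrable equations, see the survey \cite{Ma}.

The results on NLS collisions known to us all use a small parameter. Abou Salem, Fr\"ohlich and Sigal \cite{AFS} followed fast solitons for a time logarithmic in the speed. In one dimension, Perelman \cite{P} treated the collision of a large soliton with a small one, Holmer and Lin \cite{HL} studied widely separated solitons with equal or opposite phases, and Moutinho \cite{Mo} showed that slow stable solitons with opposite phases collide almost elastically.

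For $q=2$, the scattering theorem of Dodson \cite{D} requires a mass below $a^*$, whereas an odd two-soliton has mass $2a^*$. Odd solutions at twice the ground state level were classified by Gustafson and Inui \cite{GI} for mass supercritical powers on the line. Closest in spirit to our problem is the theorem of Jendrej and Lawrie \cite{JL}, by which an equivariant wave map that is a pure two-bubble in one time direction scatters in the other.

Our {\em main result} gives the outcome of the collision for $q=2$, with no restriction on the speed.

\begin{thm}\label{thm1}
Let $q=2$. For every $k>0$ there exists an odd two-soliton, and every odd two-soliton $u$ is global and scatters. That is, there exists $u_+\in\Sigma$ such that
\[
\lim_{t\to-\infty}\|u(t)-R^+(t)+R^-(t)\|_\Sigma=0
\quad\text{and}\quad
\lim_{t\to+\infty}\|e^{-it\Delta}u(t)-u_+\|_\Sigma=0 .
\]
\end{thm}

Thus the collision never causes blow-up and no soliton survives it: the whole mass $2a^*$ leaves as a free wave. This {\em annihilation} persists for almost critical powers, where the solitons are stable.

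\begin{thm}\label{thm2}
Let $0<k_1<k_2$. There exists $q_*<2$ such that, for all $q\in(q_*,2)$ and $k\in[k_1,k_2]$, equation (\ref{nls}) has an odd two-soliton which scatters.
\end{thm}

\begin{rem}
The number $q_*$ must depend on $k_1$. By the Pohozaev identities, an odd two-soliton has energy $(2k^2-2+q)\|Q_q\|_2^2$, while a nonzero scattering solution has positive energy. Annihilation is therefore impossible if $2k^2\le2-q$.
\end{rem}

\begin{rem}
Odd solutions are the solutions of the Dirichlet problem in the half-plane $\{x>0\}$. After scaling and a Galilean boost in $y$, Theorem \ref{thm1} says that a soliton of the cubic equation is destroyed by a flat wall, whatever its size, speed and angle of incidence. We do not treat solitons of different sizes, or other relative phases.
\end{rem}

Theorem \ref{thm1} is proved by contradiction. If $u$ does not scatter, energy estimates of the kind introduced by Merle \cite{M93} and Banica \cite{B} show that $u$ emits no radiation at all. We deduce that $u$ decays exponentially in the transverse variable $y$, and we identify its tail up to terms of fifth order. Here we use a splitting into incoming and outgoing waves, as in \cite{E,T}, and exponentially weighted estimates in the manner of Kenig, Ponce and Vega \cite{KPV}. Finally, for every $k$ the cubic interaction of the two tails is resonant at a complex frequency, and the terms of fifth order cannot cancel the resulting singularity. Tails were used to exclude elastic collisions for the quartic KdV equation in \cite{MM15}. The last step is also reminiscent of the theorem of Aks \cite{A} that scattering implies particle production.

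Section 2 contains the construction of odd two-solitons, uniformly as $q\nearrow2$, and the energy estimates. The tails are studied in Section 3. In Section 4 we locate the resonance and prove Theorems \ref{thm1} and \ref{thm2}.

\section{Two-Solitons and Energy Estimates}

We write $F(v):=|v|^qv$ and begin with three standard facts, see \cite{ca}. First, the Strichartz estimates for $u$, $\nabla u$ and $(z+2it\nabla)u$ show that, for a maximal solution in $\Sigma$,
\begin{equation}\label{crit}
|u|^q\in L^2([t_0,T)\times\R^2)\quad\Longrightarrow\quad T=\infty\text{ and $u$ scatters}.
\end{equation}
Second, on a bounded time interval, solutions which are bounded in $H^1$ depend continuously in $L^\infty_tL^2_z\cap L^4_{t,z}$ on their data in $L^2$, and on perturbations of the potential $|u|^q$ in $L^2_{t,z}$. We call this {\em $L^2$ stability}. Third, given $t_0$, put $t_1=t_0-1$. The pseudo-conformal transformation
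\begin{equation}\label{pc}
u(t,z)=\frac{1}{t-t_1}\,e^{\frac{i|z|^2}{4(t-t_1)}}\,w\Big(s,\frac{z}{t-t_1}\Big),\qquad s=-\frac1{t-t_1},
\end{equation}
maps $[t_0,\infty)$ onto $[-1,0)$ and turns (\ref{nls}) into $iw_s+\Delta w+|s|^{q-2}|w|^qw=0$.

The next lemma follows the compactness scheme of \cite{M90,MM06}. We give the proof because we need constants which do not depend on $q$.

\begin{lem}\label{le:ex}
Let $0<k_1<k_2$. There exist $q_0<2$, $t_0<0$ and $\gamma,C>0$ such that, for all $q\in[q_0,2]$ and $k\in[k_1,k_2]$, there is an odd two-soliton with $T>t_0$ and
\[
\|u(t)-R_q(t)\|_\Sigma\le Ce^{\gamma t}\quad\text{for }t\le t_0 .
\]
\end{lem}

\noindent{\bf Proof.} We recall from \cite[Section 2]{GZZ}, after a rescaling, that $Q_q\to Q$ in $H^1$ as $q\nearrow2$, and that $Q_q+|\nabla Q_q|\le Ce^{-\delta|z|}$ with $C,\delta>0$ independent of $q$. Put $\gamma=\delta k_1/4$.

Let $L_+=-\Delta+1-3Q^2$, $L_-=-\Delta+1-Q^2$ and $\Lambda Q=Q+z\cdot\nabla Q$, and let $\varrho$ be the radial, exponentially decaying solution of $L_+\varrho=|z|^2Q$. Then
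\begin{equation}\label{alg}
\begin{gathered}
L_-Q=0,\qquad L_+\Lambda Q=-2Q,\qquad L_-(|z|^2Q)=-4\Lambda Q,\\
L_+\nabla Q=0,\qquad L_-(zQ)=-2\nabla Q .
\end{gathered}
\end{equation}
For real $f,g\in H^1$ define the vector of $L^2$ products
\[
b:=\big((f,Q),\,(g,\Lambda Q),\,(f,|z|^2Q),\,(g,\varrho),\,(g,\nabla Q),\,(f,zQ)\big).
\]
Weinstein's coercivity estimate \cite{W85} states that
\begin{equation}\label{coer}
(L_+f,f)+(L_-g,g)\ge c\|f+ig\|_{H^1}^2-C|b|^2 .
\end{equation}

Take $t_n\to-\infty$, let $u_n$ be the solution with $u_n(t_n)=R_q(t_n)$, and put $\eta=u_n-R_q$. This function is odd in $x$. Assume that
\begin{equation}\label{boot}
\|\eta(t)\|_{H^1}\le e^{\gamma t}\quad\text{on }[t_n,t^*],\quad\text{where }t^*\le t_0 .
\end{equation}
We show that then $\|\eta(t)\|_{H^1}=o(1)e^{\gamma t}$. Here $o(1)\to0$ as $t_0\to-\infty$ and $q_0\nearrow2$, uniformly in all other parameters. Note that $W_q:=F(R_q)-F(R_q^+)+F(R_q^-)$ satisfies $\|(1+|z|)W_q\|_2\le Ce^{3\gamma t}$.

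Write $e^{ikx-i(1-k^2)t}\eta(t,z)=(f+ig)(t,x+2kt,y)$. Then $f_t=L_-g$ and $g_t=-L_+f$, up to terms whose products with the functions in the definition of $b$ are $o(1)e^{\gamma t}$. By (\ref{alg}), $b'=Nb+o(1)e^{\gamma t}$ with a constant, strictly lower triangular matrix $N$. Since $b(t_n)=0$, successive integration gives
\begin{equation}\label{b}
|b(t)|=o(1)e^{\gamma t}.
\end{equation}

Let $\theta_0:\R\to[-1,1]$ be smooth and odd with $\theta_0=1$ on $[1,\infty)$. Put $\theta=\theta_0(x/(k|t|))$ and
\[
J(t,v):=E_q(v)+(1+k^2)\|v\|_2^2+2k\int\theta\,\im(\bar vv_x)\,dz .
\]
Mass and energy are conserved, and
\begin{align*}
\frac{d}{dt}\int\theta\im(\bar u_n\partial_xu_n)=\int\Big(&\theta_t\im(\bar u_n\partial_xu_n)+2\theta_x|\partial_xu_n|^2\\
&-\frac{\theta_{xxx}}2|u_n|^2-\frac{q\,\theta_x}{q+2}|u_n|^{q+2}\Big).
\end{align*}
The last integrand is supported in $|x|\le k|t|$, where the $H^1$ norm of $R_q$ is $O(e^{3\gamma t})$. Hence $|\frac d{dt}J(t,u_n)|\le C|t|^{-1}e^{2\gamma t}$.

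The soliton $R_q^\pm$ is a critical point of $J$ with $\theta$ replaced by $\mp1$. Therefore $J(t,R_q+\eta)$ equals a constant plus $H(\eta)+O(e^{3\gamma t})$, where
\begin{align*}
H(\eta)=\int\Big(&|\nabla\eta|^2+(1+k^2)|\eta|^2+2k\theta\im(\bar\eta\eta_x)\\
&-|R_q|^q|\eta|^2-q|R_q|^{q-2}(\re\bar R_q\eta)^2\Big)dz .
\end{align*}
It follows that $H(\eta)\le C|t|^{-1}e^{2\gamma t}$.

Choose a partition $\phi_+^2+\phi_-^2+\phi_0^2=1$ with gradients $O(|t|^{-1})$, such that $\phi_\pm$ is supported within distance $k|t|$ of the center of $R_q^\pm$ and equals $1$ within half that distance. Then $H(\eta)=\sum H(\phi_j\eta)+O(t^{-2})\|\eta\|_2^2$. Since $|\theta|\le1$, we have $H(\phi_0\eta)\ge c\|\phi_0\eta\|_{H^1}^2$. To the other two terms we apply (\ref{coer}) and the oddness of $\eta$. We obtain
\[
(c-o(1))\|\eta\|_{H^1}^2\le H(\eta)+C|b|^2\le o(1)e^{2\gamma t},
\]
where (\ref{b}) was used. By continuity, (\ref{boot}) holds on $[t_n,t_0]$ for suitable $t_0$ and $q_0$.

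Next, $\im\bar\eta(F(u_n)-F(R_q))=(|u_n|^q-|R_q|^q)\im\bar\eta R_q$ and $|z|^2|R_q|\le Ct^2$. Thus
\[
\frac d{dt}\|z\eta\|_2^2\le Ce^{\gamma t}\|z\eta\|_2+Ct^2e^{2\gamma t},
\]
and so $\|z\eta\|_2\le C|t|e^{\gamma t}$. Since $\Sigma$ embeds compactly in $L^2$, a subsequence of $u_n(t_0)$ converges in $L^2$. By $L^2$ stability, $u_n$ converges to a solution with the required properties, with $\gamma/2$ in place of $\gamma$. \qed\\

From now until the end of the proof of Theorem \ref{thm1}, we take $q=2$ and suppose that $u$ is an odd two-soliton such that, for some $t_0<T$,
\begin{equation}\label{contra}
\|u\|_{L^4([t_0,T)\times\R^2)}=\infty .
\end{equation}
In view of (\ref{crit}), our aim is to reach a contradiction. We first show that $u$ does not radiate.

\begin{lem}\label{le:loc}
Assume (\ref{contra}). Then there exist $C$ and $y_0>0$ such that, for all $t<T$,
\begin{gather}
\int_{\R^2}\big(y^2+(|x|-2k|t|)^2\big)|u(t)|^2dz\le C,\label{var}\\
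\int_{\max\{|y|,\,|x|-2k|t|\}>y_0}|\nabla u(t)|^2dz\le C.\label{ext}
\end{gather}
If $T<\infty$, then moreover $\|yu(t)\|_2\to0$ as $t\nearrow T$.
\end{lem}

\noindent{\bf Proof.} Put $M=2a^*$ and $I_0=2\|zQ\|_2^2$. The conservation laws, the virial identity and (\ref{in}) give
\begin{equation}\label{cons}
\|u\|_2^2=M,\quad E(u)=k^2M,\quad\int y|u|^2=0,\quad\|zu\|_2^2=4k^2Mt^2+I_0 .
\end{equation}
Recall from \cite{W83} the sharp inequality $\|f\|_4^4\le\frac2{a^*}\|f\|_2^2\|\nabla f\|_2^2$. Applying it to the two halves of an odd function, we get
\begin{equation}\label{pos}
E(v)\ge0\quad\text{if $v\in H^1$ is odd in $x$ and }\|v\|_2^2\le M .
\end{equation}
Let $v$ be an odd solution of mass $M$, and let $\varphi$ be real, Lipschitz and even in $x$. As in \cite{B}, the quadratic polynomial $\lambda\mapsto E(e^{i\lambda\varphi}v)$ is non-negative, and its discriminant yields
\begin{equation}\label{ban}
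\Big|\frac d{dt}\int\varphi|v|^2\Big|\le2E(v)^{1/2}\|v\nabla\varphi\|_2 .
\end{equation}
In particular, $\bar x(t):=M^{-1}\int|x||u(t)|^2$ satisfies $|\bar x'|\le2k$. By (\ref{in}), $\bar x+2kt\to0$ as $t\to-\infty$, and hence $\bar x\ge-2kt$ for all $t<T$.

We claim that also $\bar x\ge2kt$. Let $w$ be defined by (\ref{pc}) on $[-1,S)$, where $S=-1/(T-t_1)\le0$. The $L^4_{t,z}$ norm is invariant, so $\|\nabla w(s_n)\|_2\to\infty$ for some $s_n\nearrow S$. The functions $f_n=w(s_n)1_{\{x>0\}}$ have mass $a^*$, bounded energy and $\|\nabla f_n\|_2\to\infty$. For such a sequence it is known \cite{HK} that, along a subsequence, $|f_n(\cdot+z_n)|^2\rightharpoonup a^*\delta_0$ for some $z_n\in\R^2$. Since $\|zw(s)\|_2$ is bounded, we may assume that $z_n\to(x_*,y_*)$.

Apply (\ref{ban}) to $w$ and $\varphi=\min\{(|x|-x_*)^2+(y-y_*)^2,L\}$. Since $|\nabla\varphi|^2\le4\varphi$, the function $(\int\varphi|w(s)|^2)^{1/2}$ is Lipschitz with a constant independent of $L$. It tends to $0$ along $s_n$. Letting $L\to\infty$, we find
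\[
\int\big((|x|-x_*)^2+(y-y_*)^2\big)|w(s)|^2dz\le C(S-s)^2 .
\]
A second moment is smallest about the mean. Returning to $u$ and using (\ref{cons}), we thus obtain for $t_0\le t<T$
\[
I_0+M(4k^2t^2-\bar x^2)=\int\big((|x|-\bar x)^2+y^2\big)|u|^2dz\le C\Big(1-\frac{t-t_1}{T-t_1}\Big)^2 .
\]
If $T<\infty$, this gives $\|yu\|_2\to0$, and $\bar x>2k|t|$ near $T$. If $T=\infty$, it gives $\liminf_{t\to\infty}(\bar x-2kt)\ge0$. As $\bar x-2kt$ is non-increasing, the claim follows in both cases. The left side of (\ref{var}) equals $I_0+4kM|t|(2k|t|-\bar x)$, which is therefore at most $I_0$.

To prove (\ref{ext}), take $\chi_0^2+\chi_1^2=1$, where $\chi_0,\chi_1$ are smooth functions of $\max\{|y|,|x|-2k|t|\}$, and $\chi_1$ increases from $0$ to $1$ on $[y_0-1,y_0]$. We have $E(\chi_0u)\ge0$ by (\ref{pos}), and $1-\chi_0^4\le2\chi_1^2$. The Sobolev inequality and (\ref{var}) then give
\[
\|\nabla(\chi_1u)\|_2^2\le C+\int\chi_1^2|u|^4\le C+C\|\nabla(\chi_1|u|^2)\|_1^2\le C+\frac{C}{y_0^2}\|\nabla(\chi_1u)\|_2^2 .
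\]
Taking $y_0$ large completes the proof. \qed

\section{Exponential Tails}

In this section we improve the algebraic decay (\ref{var}) to exponential decay with precise rates. We first obtain some positive rate.

\begin{lem}\label{le:exp}
Assume (\ref{contra}). For each $\kappa\in(0,1]$ there exists $\mu>0$ such that
\begin{equation}\label{expy}
\sup_{t<T}\|e^{\mu(y-\kappa|t|)}u(t)\|_2<\infty,
\end{equation}
and, if $T=\infty$,
\begin{equation}\label{expx}
\sup_{t\in\R}\|e^{\mu(x-(2k+\kappa)|t|)}u(t)\|_2<\infty .
\end{equation}
\end{lem}

\noindent{\bf Proof.} Let $\tau$ be large. All constants below are independent of $\tau$. For $-\tau\le t<T$ write
\[
u(t,z)=\frac{\sqrt\tau}{t+2\tau}\,e^{\frac{i|z|^2}{4(t+2\tau)}}\,w\Big(s,\frac{\sqrt\tau\,z}{t+2\tau}\Big),\qquad s=\frac{t+\tau}{t+2\tau}.
\]
Then $w$ solves the cubic equation on an interval $[0,S)$ with $S\le1$. For $L\ge5$ set
\[
N(L):=\|w\|_{L^4([0,S)\times\{y>L\})}+\sup_{0\le s<S}\|w(s)\|_{L^2(y>L)} .
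\]
In the variables of $u$, this half-plane is $y>r(t):=L(t+2\tau)/\sqrt\tau$. By Lemma \ref{le:loc} and the Gagliardo-Nirenberg inequality in a half-plane, $\int_{y>r}(|u|^2+|u|^4)\le Cr^{-2}$. Using also the last statement of that lemma, we get
\begin{equation}\label{start}
N(L)\le CL^{-1/2},\qquad\lim_{s\nearrow S}\|w(s)\|_{L^2(y>L)}=0 .
\end{equation}
Moreover, (\ref{in}) gives
\begin{equation}\label{data}
\|w(0)\|_{L^2(y>L)}\le Ce^{-\gamma\tau}+Ce^{-cL\sqrt\tau}\le Ce^{-cL^2}\quad\text{for }L\le\sqrt\tau .
\end{equation}
We claim that
\begin{equation}\label{rec}
N(\sqrt2L)\le C_1N(L)^3+C_1e^{-cL^2}\quad\text{for }5\le L\le\sqrt\tau .
\end{equation}

Let $p(\lambda)=\pi^{-1/2}\int_{-\infty}^\lambda e^{-r^2}dr$ and $P=p(-i\partial_y)$. This operator is bounded on $L^2$ and on $L^{4/3}$. For $0\le\sigma\le1$, the kernel of $Pe^{-i\sigma\partial_y^2}$ is
\[
K_\sigma(y)=\frac1{2\pi}\int e^{iy\lambda+i\sigma\lambda^2}p(\lambda)\,d\lambda .
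\]
Since $1-p(\lambda)=p(-\lambda)$, the kernel of $(1-P)e^{i\sigma\partial_y^2}$ is $\overline{K_\sigma}$. The function $p$ is entire, and $|p(r+ih)|\le e^{h^2-r^2}$ for $r\le0$. Hence
\[
|e^{i\sigma\lambda^2}p(\lambda)|\le1+e^{h^2+2|r|h-r^2}\quad\text{for }\lambda=r+ih,\ r\in\R,\ h\ge0 .
\]
For $0\le h\le a+|r|/4$ the right side is at most $2e^{5a^2}$. For $y>0$ we may therefore move the contour to $h=a+|r|/4$, and the choice $a=y/10$ gives
\begin{equation}\label{ker}
|K_\sigma(y)|+|K_\sigma'(y)|\le Ce^{-y^2/21}\quad\text{for }y\ge1 .
\end{equation}

Let $\chi_L(y)$ be a translate of a fixed smooth function, increasing from $0$ to $1$ on $[L,L+1]$. Then $v=\chi_Lw$ solves
\[
iv_s+\Delta v=g:=-\chi_L|w|^2w+2\partial_y(\chi_L'w)-\chi_L''w .
\]
For $s<S'<S$, we compute $(1-P)v$ from the past and $Pv$ from the future:
\begin{align*}
v(s)={}&(1-P)\Big(e^{is\Delta}v(0)-i\int_0^se^{i(s-s')\Delta}g(s')\,ds'\Big)\\
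&+P\Big(e^{i(s-S')\Delta}v(S')+i\int_s^{S'}e^{i(s-s')\Delta}g(s')\,ds'\Big).
\end{align*}
By the Strichartz estimates, (\ref{start}) and (\ref{data}), the two free waves and the cubic term contribute at most $Ce^{-cL^2}+CN(L)^3$ to $N(\sqrt2L)$ as $S'\nearrow S$.

The rest of $g$ is supported in $L\le y'\le L+1$. We move its derivative onto the kernel, and use (\ref{ker}) and the Strichartz estimate for $e^{is\partial_x^2}$. For fixed $s'$, $y'$ and $y>\sqrt2L$, the resulting integrand has norm at most
\[
Ce^{-(y-y')^2/21}\|w(s',\cdot,y')\|_{L^2_x}\quad\text{in }L^\infty_sL^2_x\cap L^4_{s,x}.
\]
By Minkowski's inequality, this part contributes at most $Ce^{-cL^2}$. This proves (\ref{rec}).

Fix $\eps>0$ with $C_1\eps^2\le1/2$, and then a large $L_0$. By (\ref{start}), (\ref{rec}) and induction, $N(2^{n/2}L_0)\le\eps e^{-2^n}$ as long as $2^{n/2}L_0\le\sqrt\tau$. Thus $N(L)\le Ce^{-cL^2}$ for $5\le L\le\sqrt\tau$. Given $t<T$ and a large $h$, take $\tau=\max\{-t,0\}+h$ and $L=\kappa\sqrt\tau$. We obtain
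\[
\|u(t)\|_{L^2(y>\kappa(|t|+2h))}\le Ce^{-c\kappa^2h},
\]
which implies (\ref{expy}).

If $T=\infty$, we repeat the argument for $w$ in the half-planes $x>2k\sqrt\tau+L$. They correspond to $x>2k(t+2\tau)+r(t)$, and $t+2\tau\ge|t|$. So (\ref{start}) and (\ref{data}) remain true, and (\ref{expx}) follows. \qed\\

We next fix some notation. Let $y_0$ be as in Lemma \ref{le:loc}; it may be enlarged below. Let $\chi(y)$ increase smoothly from $0$ to $1$ on $[y_0,y_0+1]$. If $T=\infty$, put $\psi\equiv1$. If $T<\infty$, put $u=0$ for $t\ge T$, and let $\psi(t)$ be smooth, equal to $1$ near $-\infty$, and supported in $(-\infty,T)$. By Lemma \ref{le:loc},
\[
\eta:=\chi(u-\psi R)
\]
belongs to $C(\R;L^2)$. It solves $(i\partial_t+\Delta)\eta=G$, where
\begin{equation}\label{G}
\begin{split}
G={}&-\chi F(u)+\psi\chi\big(F(R^+)-F(R^-)\big)-i\psi'\chi R\\
&+2\partial_y\big(\chi'(u-\psi R)\big)-\chi''(u-\psi R).
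\end{split}
\end{equation}
By (\ref{in}) and (\ref{ext}), $\eta$ and $G$ satisfy the condition
\begin{equation}\label{past}
f=0\ \text{ for }y<0,\qquad\|f(t)\|_2\le C\min\{1,e^{\gamma t}\}\ \text{ for }t\in\R .
\end{equation}

Let $\X=L^\infty_tL^2_z\cap L^3_tL^6_z$ and $\Y=L^1_tL^2_z$. For $\sigma>0$ and $\kappa\ge0$, we write $f\in\X(\sigma,\kappa)$ if
\[
e^{\sigma'(y-\kappa'|t|)}f\in\X\quad\text{for all }0<\sigma'<\sigma\text{ and }\kappa'>\kappa ,
\]
and we define $\Y(\sigma,\kappa)$ in the same way. The next lemma says that a solution with some exponential decay inherits almost all the decay of its source.

\begin{lem}\label{le:lin}
Let $f\in C(\R;L^2)$ and $g=(i\partial_t+\Delta)f$ both satisfy (\ref{past}). Suppose that $f\in\X(\mu,\kappa)$ for some $\mu>0$, and that $g\in\Y(\sigma,\kappa)$. Then
\[
f\in\X(\tilde\sigma,\kappa),\quad\text{where}\quad\tilde\sigma=\frac{\sigma}{1+2\kappa\sigma/\gamma}.
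\]
\end{lem}

\noindent{\bf Proof.} Fix $\sigma_1<\tilde\sigma$. Choose $\sigma'<\sigma$ and $\kappa_1>\kappa$ with $2\kappa_1\sigma_1<(1-\sigma_1/\sigma')\gamma$. Then
\begin{equation}\label{ga}
g_{a,b}:=e^{a(y-bt)}g\in\Y\quad\text{for }0<a\le\sigma_1,\ \kappa<b\le\kappa_1 .
\end{equation}
For $t>0$ this is the hypothesis. For $t<0$ it follows from (\ref{past}) and
\begin{equation}\label{hol}
\|e^{\sigma_1y}g\|_2\le\|e^{\sigma'y}g\|_2^{\sigma_1/\sigma'}\|g\|_2^{1-\sigma_1/\sigma'} .
\end{equation}

Denote by $\tilde g(t,\xi,\lambda)$ the Fourier transform in $(x,y)$. For fixed $t$ and $0<\im\lambda<\sigma_1$, consider the $L^2_\xi$-valued functions
\[
\Phi_-=-i\int_{-\infty}^te^{-i(t-s)(\xi^2+\lambda^2)}\tilde g(s)\,ds,\qquad
\Phi_+=i\int_t^\infty e^{-i(t-s)(\xi^2+\lambda^2)}\tilde g(s)\,ds .
\]
By (\ref{ga}), $\Phi_-$ is holomorphic for $2\re\lambda<\kappa_1$, and $\Phi_+$ is holomorphic for $2\re\lambda>\kappa$. When $\im\lambda$ is small, each of them equals $\tilde f(t)$ by Duhamel's formula. Indeed, the boundary term at $+\infty$ vanishes because $f\in\X(\mu,\kappa)$, and the one at $-\infty$ vanishes by (\ref{past}) and the interpolation (\ref{hol}) for $f$. Hence $\Phi_-=\Phi_+$ on the rectangle where both are defined. Together they continue $\tilde f(t)$ to the strip $0<\im\lambda<\sigma_1$.

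Fix $b\in(\kappa,\kappa_1)$. On the line $\lambda=r+ia$, we use $\Phi_-$ for $2r<b$ and $\Phi_+$ for $2r>b$. In both cases
\[
e^{-abt}\Phi_\pm=\pm i\int_{\pm(s-t)>0}e^{-a|2r-b||t-s|}\,e^{-i(t-s)(\xi^2+r^2-a^2)}\,\tilde g_{a,b}(s,\xi,r)\,ds .
\]
The $L^2$ norm of this expression is bounded, locally uniformly in $a\in(0,\sigma_1)$. By the Paley-Wiener theorem, it is the Fourier transform of $e^{a(y-bt)}f(t)$. The multiplier $e^{-a|2r-b||t-s|}$ is a convolution with a modulated Poisson kernel, so it is a contraction on $L^2$ and on $L^6$. Minkowski's inequality and the Strichartz estimate now give $\|e^{a(y-bt)}f\|_\X\le C\|g_{a,b}\|_\Y$. Since $t\le|t|$, the lemma follows. \qed\\

A function which is bounded in $L^2$ and supported in $y_0\le y\le y_0+1$ lies in every $\Y(\sigma,0)$. Up to such functions, we may replace $\chi F(u)$ by $F(\chi u)$ in (\ref{G}). Also $\chi R^\pm\in\X(1,0)\cap\Y(1,0)$, because $Q\le Ce^{-|z|}$.

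Let $0<\kappa\le\min\{1,\gamma/3\}$. Interpolating (\ref{expy}) with the $L^8$ bound given by (\ref{ext}), we get $\chi u\in\X(\sigma,\kappa)$ for some $\sigma>0$. Whenever this holds with $\sigma\le1/4$, H\"older's inequality gives $G\in\Y(3\sigma,\kappa)$, and Lemma \ref{le:lin} gives $\eta,\chi u\in\X(2\sigma,\kappa)$. After finitely many steps we reach $\sigma=1/2$. Since $\kappa$ is arbitrary,
\begin{equation}\label{half}
\eta,\ \chi u\in\X(1/2,0).
\end{equation}

For slow collisions we need rates which depend on the frequency in $x$. From now on a hat denotes the transform $\hat f(\xi)=\int e^{-i\xi x}f\,dx$ in the variable $x$ only.

\begin{lem}\label{le:Q}
{\rm(i)} Let $0\le\beta<1$. For all large $y$ and all $\zeta\in\R$,
\[
|\hat Q(\zeta,y)|\le Cy\,e^{-y(\sqrt{1-\beta^2}+\beta|\zeta|)} .
\]
{\rm(ii)} Let $n\in\{1,2\}$. Uniformly for $\zeta$ in a complex neighborhood of any compact real interval,
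\[
\widehat{Q^n}(\zeta,y)=\big(a_n(\zeta)+o(1)\big)\,y^{\frac{1-n}2}e^{-y\sqrt{n^2+\zeta^2}}\quad\text{as }y\to+\infty,
\]
where $a_n$ is continuous and does not vanish.
\end{lem}

\noindent{\bf Proof.} The function $\phi(r)=r^{1/2}e^rQ(r)$ has a limit $\phi_\infty>0$ at infinity \cite{GNN}. The equation for $Q$ gives
\[
\phi(r)=\phi_\infty-\int_0^\infty\frac{1-e^{-2\rho}}2\Big(\frac{\phi(r+\rho)}{4(r+\rho)^2}+\frac{e^{-2(r+\rho)}\phi(r+\rho)^3}{r+\rho}\Big)d\rho .
\]
For large $r_0$, the right side is a contraction on the holomorphic functions bounded by $2\phi_\infty$ in $\re r>r_0$. So $\phi$ extends to this half-plane, and $\phi\to\phi_\infty$ as $\re r\to\infty$. Substituting $x=yX$, we have
\[
\widehat{Q^n}(\zeta,y)=y^{1-\frac n2}\int e^{-y\Psi(X)}\,\frac{\phi(y\sqrt{1+X^2})^n}{(1+X^2)^{n/4}}\,dX,\qquad\Psi(X)=i\zeta X+n\sqrt{1+X^2}.
\]
For large $y$ we may integrate along $X=s-ib$, $s\in\R$, where $|b|<1$. If $\zeta$ and $b$ are real, then
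\[
\re\Psi(s-ib)\ge\zeta b+n\sqrt{1-b^2+s^2}.
\]
The choice $b=\pm\beta$ proves (i).

For (ii) take $b=\zeta/\sqrt{n^2+\zeta^2}$. Then $s=0$ is a non-degenerate critical point, with critical value $\sqrt{n^2+\zeta^2}$. Moreover $\re(\Psi(s-ib)-\Psi(-ib))\ge c\min\{s^2,|s|\}$ for real $\zeta$, and hence for nearby complex $\zeta$. Laplace's method gives (ii). \qed\\

We now set
\begin{equation}\label{ab}
(\alpha,\beta):=\Big(k,\frac{1-k^2}{1+k^2}\Big)\ \text{ if }k<1,\qquad(\alpha,\beta):=(1,0)\ \text{ if }k\ge1 .
\end{equation}
In both cases $\alpha=\sqrt{1-\beta^2}-\beta k>0$.

\begin{lem}\label{le:five}
Assume (\ref{contra}) and $T=\infty$. Let $\xi_0\in\R$ and $0<\sigma<5\alpha+\beta|\xi_0|$. Then there exists $m\in C_c^\infty(\R)$, equal to $1$ near $\xi_0$, such that
\[
m(-i\partial_x)\big[\chi(F(u)-F(R))\big]\in\Y(\sigma,0).
\]
\end{lem}

\noindent{\bf Proof.} Put $\mu_0=\min\{\alpha,1/2\}$ and $\omega_{\mu,n}(\xi)=\min\{\mu,n\alpha+\beta|\xi|\}$ for $\mu\ge\mu_0$. We say that $f$ has rate $\omega$ in $\X$ if
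\[
m(-i\partial_x)f\in\X\big(\inf\nolimits_{\operatorname{supp}m}\omega,\,0\big)\quad\text{for every }m\in\mathbb C+C_c^\infty(\R),\ m\not\equiv0,
\]
and similarly in $\Y$. The functions $\chi R^\pm$ have rate $\omega_{\mu,1}$ in $\X$ for every $\mu$. This is clear if $\beta=0$. If $\beta>0$, it follows from Lemma \ref{le:Q}(i) with $\zeta=\xi\mp k$ and the Hausdorff-Young inequality.

If $f_i$ has rate $\omega_{\mu,n_i}$ in $\X$ for $i=1,2,3$, then $f_1\bar f_2f_3$ has rate $\omega_{\mu+2\mu_0,\,n_1+n_2+n_3}$ in $\Y$. To see this, decompose each $f_i$ by a finite partition of unity in $\xi$, such that the rates oscillate arbitrarily little on each piece. Then apply H\"older's inequality to each product of pieces, and use
\[
\sum_{i=1}^3\omega_{\mu,n_i}(\xi_i)\ge\omega_{\mu+2\mu_0,\,n_1+n_2+n_3}(\xi_1-\xi_2+\xi_3).
\]

By (\ref{half}), $\chi u$ has rate $\omega_{\mu,1}$ for $\mu=\mu_0$. Suppose that this holds for some $\mu$. Since $\psi\equiv1$, $G$ then has rate $\omega_{\mu+2\mu_0,3}$. Lemma \ref{le:lin} with $\kappa=0$, applied to $m(-i\partial_x)\eta$, shows that $\eta$ has the same rate. So $\chi u=\eta+\chi R$ has rate $\omega_{\mu+2\mu_0,1}$. By induction, $\chi u$ has rate $\omega_{\mu,1}$ and $\eta$ has rate $\omega_{\mu,3}$ for all $\mu$. Each term of $F(\chi u)-F(\chi R)$ contains a factor $\eta$. This difference therefore has rate $\omega_{\mu,5}$ for all $\mu$, which proves the lemma. \qed

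\section{Resonance and Annihilation}

This section completes the proofs of Theorems \ref{thm1} and \ref{thm2}. We test the equation for $\eta$ against exponential free waves. For $\nu=\sqrt{\tau+\xi^2}$, put
\[
A[f](\xi,\tau):=\iint\hat f(t,\xi,y)\,e^{\nu y-i\tau t}\,dy\,dt .
\]
Integration by parts gives $A[(i\partial_t+\Delta)f]=0$, provided that the integrals for $f$ and $(i\partial_t+\Delta)f$ converge absolutely.

The interaction of the two solitons is
\begin{align*}
W&:=F(R)-F(R^+)+F(R^-)\\
&=\sum_{j=\pm1,\pm3}c_j\,e^{ijkx+i(1-k^2)t}\,Q^{n_j}(x-2kt,y)\,Q^{3-n_j}(x+2kt,y),
\end{align*}
where $(c_j,n_j)=(-1,2),(2,1),(-2,2),(1,1)$ for $j=3,1,-1,-3$, respectively. Using $x\mp2kt$ as variables of integration, we find $A[\chi W]=\sum_jA_j$, where
\begin{equation}\label{Aj}
A_j=\frac{c_j}{4k}\int\chi(y)\,e^{\nu y}\,\widehat{Q^{n_j}}(\zeta_1,y)\,\widehat{Q^{3-n_j}}(\zeta_2,y)\,dy,
\end{equation}
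and $\zeta_1,\zeta_2$ are determined by
\[
\zeta_1+\zeta_2=\xi-jk,\qquad 2k(\zeta_2-\zeta_1)=\tau-1+k^2 .
\]
By Lemma \ref{le:Q}(ii), the integrand in (\ref{Aj}) is asymptotic to a nonzero multiple of $y^{-1/2}e^{-(d_j-\nu)y}$, where
\[
d_j(\xi,\tau):=\sqrt{n_j^2+\zeta_1^2}+\sqrt{(3-n_j)^2+\zeta_2^2}.
\]
Thus $A_j$ becomes singular where $h_j:=d_j^2-\tau-\xi^2$ vanishes. The next lemma finds such a resonance for every $k$.

\begin{lem}\label{le:res}
Let $k>0$, and let $\alpha,\beta$ be given by (\ref{ab}). There exist $j\in\{1,3\}$, $\xi_0>0$ and a real analytic function $\Gamma$ near $\xi_0$ such that, with $\tau_0=\Gamma(\xi_0)$,
\begin{itemize}
\item[\rm(i)] $h_j(\xi,\Gamma(\xi))=0$ near $\xi_0$, and $\partial_\tau h_j(\xi_0,\tau_0)<0$;
\item[\rm(ii)] $h_j(\xi_0,\tau)>0$ for $\tau<\tau_0$, and $h_l(\xi_0,\tau)>0$ for $\tau\le\tau_0$ and $l\ne j$;
\item[\rm(iii)] $\Gamma'(\xi_0)<-2k$;
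\item[\rm(iv)] $\nu_0:=\sqrt{\tau_0+\xi_0^2}<5\alpha+\beta\xi_0$.
\end{itemize}
\end{lem}

\noindent{\bf Proof.} By the triangle inequality in $\R^2$, $e_j:=d_j^2-9-(\xi-jk)^2\ge0$, with equality if and only if $\zeta_1/n_j=\zeta_2/(3-n_j)$. Hence
\begin{equation}\label{hj}
h_j=\ell_j(\xi)-\tau+e_j\ge\ell_j(\xi)-\tau,\qquad\ell_j(\xi):=9+(\xi-jk)^2-\xi^2 .
\end{equation}
We choose
\begin{align*}
&j=3,\quad(\xi_*,\tau_*)=\Big(\frac{3(1+k^2)}{2k},\,0\Big)&&\text{if }k<\sqrt3,\\
&j=1,\quad(\xi_*,\tau_*)=\Big(k+\frac3k,\,3-k^2\Big)&&\text{if }k\ge\sqrt3 .
\end{align*}
At this point $(\zeta_1,\zeta_2)$ equals $\frac{1-k^2}{2k}(2,1)$ in the first case and $\frac1k(1,2)$ in the second. In both cases $e_j$ attains its minimum $0$ there, and $\tau_*=\ell_j(\xi_*)$. So $h_j=0$, $\partial_\tau h_j=-1$ and $\partial_\xi h_j=-2jk$ at $(\xi_*,\tau_*)$. The implicit function theorem gives $\Gamma$ near $\xi_*$, with $\Gamma\ge\ell_j$ and $\Gamma'(\xi_*)=-2jk$. For all $\xi_0$ near $\xi_*$, this and (\ref{hj}) prove (i) and the first part of (ii).

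Put $\nu_*=\sqrt{\tau_*+\xi_*^2}$. If $k<1$, then $\nu_*=\xi_*=3\alpha+\beta\xi_*$. If $k\ge1$, then $\nu_*\le\sqrt{12}<5$. So (iv) also holds for all $\xi_0$ near $\xi_*$. By (\ref{hj}), it remains to choose $\xi_0$ such that (iii) holds and $\Gamma(\xi_0)<\ell_l(\xi_0)$ for $l\ne j$.

If $k<\sqrt3$, we take $\xi_0=\xi_*$. Then $\Gamma'(\xi_0)=-6k$. Since $\xi_*>2k$, we have $\Gamma(\xi_*)=\ell_3(\xi_*)<\ell_l(\xi_*)$ for $l\ne3$.

If $k\ge\sqrt3$, then $0<\xi_*\le2k$. So $\Gamma<\ell_l$ near $\xi_*$ for $l=-1,-3$. For $\xi<\xi_*$ close to $\xi_*$ we also have $\Gamma<\ell_3$, because
\[
\ell_3-\ell_1=4k(2k-\xi)\ge4k(\xi_*-\xi),\qquad\Gamma-\ell_1=O\big((\xi_*-\xi)^2\big).
\]
Finally, $\ell_1(\xi)-\tau=8-4k\zeta_2$, so $(\xi_*,\tau_*)$ is the only point where both $e_1=0$ and $\tau=\ell_1(\xi)$. Thus $\Gamma>\ell_1$ for $\xi\ne\xi_*$. By the mean value theorem, there are points $\xi_0<\xi_*$ arbitrarily close to $\xi_*$ with $\Gamma'(\xi_0)<\ell_1'=-2k$. \qed\\

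\noindent\textbf{Proof of Theorem \ref{thm1}.} Existence was proved in Lemma \ref{le:ex}. We assume (\ref{contra}) and derive a contradiction in three steps.\\

\noindent{\em Step 1: The case $T<\infty$.} Write $G=G_1-i\psi'\chi R$. By (\ref{half}), $G_1\in\Y(3/2,0)$. Both $G_1$ and $\eta$ vanish for $t>T$ and satisfy (\ref{past}). By the interpolation (\ref{hol}), there exists $\delta>0$ such that, for almost every real $\xi$,
\[
\iint\big(e^{5y/4}|\hat G_1(t,\xi,y)|+e^{y/4}|\hat\eta(t,\xi,y)|\big)e^{\delta|t|}\,dy\,dt<\infty .
\]
Fix such a $\xi>0$ with $\nu_1:=\sqrt{1+(\xi-k)^2}<5/4$, and let $\tau=\nu^2-\xi^2$. Then $A[G_1]$ is analytic in $\nu\in(0,5/4)$, and $A[G]=0$ for $0<\nu<1/4$. A direct computation gives
\[
A[\psi'\chi R^\pm]=\int\psi'(t)\,e^{it(1+(\xi\mp k)^2-\nu^2)}dt\int\chi(y)\,e^{\nu y}\,\hat Q(\xi\mp k,y)\,dy .
\]
By Lemma \ref{le:Q}(ii), both of these functions are analytic on $(0,\nu_1)$, so $A[G]=0$ on that interval. Now let $\nu\nearrow\nu_1$. The terms with $G_1$ and $R^-$ stay bounded. In the term with $R^+$, the first factor tends to $-1$ and the second is unbounded. This is a contradiction, and hence $T=\infty$.\\

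\noindent{\em Step 2: Estimates at complex frequencies.} We do not know that $\eta$ decays as $t\to+\infty$. To gain integrability in time we give $\xi$ a small imaginary part. Let $j,\xi_0,\Gamma$ be as in Lemma \ref{le:res}. By (iii), we can fix numbers
\[
2k<b_0<b_1<-\Gamma'(\xi_0)<b_2,\qquad b_0\le2k+1 .
\]
Suppose that $f$ satisfies (\ref{past}) and, for some $\mu>0$,
\begin{equation}\label{hyp}
\sup_t\|e^{\mu(x-b_0|t|)}f(t)\|_2<\infty,\qquad m(-i\partial_x)f\in\Y(\sigma,0),
\end{equation}
where $m$ is bounded and equals $1$ on an open interval $I\ni\xi_0$. We claim that, for $0<\sigma_1<\sigma$ and all small $\eps>0$,
\begin{equation}\label{cx}
\iint|\hat f(t,\xi_0+i\eps,y)|\,e^{\sigma_1y-\eps bt}\,dy\,dt<\infty\quad\text{for }b_1\le b\le b_2 .
\end{equation}

Fix $\sigma'\in(\sigma_1,\sigma)$ and put $H(t)=\|e^{\sigma'y}m(-i\partial_x)f(t)\|_2$. By (\ref{past}), (\ref{hyp}) and (\ref{hol}), there is $\delta_0>0$ such that $e^{-\delta t}H\in L^1(\R)$ for $0<\delta\le\delta_0$. For $t\in\R$ and $n\ge0$, the $L^2(n,n+1)$-valued function
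\[
\Phi(\xi):=e^{ib_0|t|\xi}\,\hat f(t,\xi,\cdot)
\]
lies in the Hardy space $H^2$ of the strip $0<\im\xi<\mu$, with norm bounded independently of $t$ and $n$. Let $\vartheta$ be the harmonic measure of $I$ at $\xi_0+i\eps$, so that $\vartheta\to1$ as $\eps\to0$. Since $\log\|\Phi\|$ is subharmonic, Jensen's inequality on $I$ and on the rest of the boundary gives
\[
\|\Phi(\xi_0+i\eps)\|\le C_\eps\|\Phi\|_{L^2(I)}^\vartheta\le C_\eps e^{-\vartheta\sigma'n}H(t)^\vartheta .
\]
The integral in (\ref{cx}) is therefore at most
\[
C_\eps\sum_{n\ge0}e^{(\sigma_1-\vartheta\sigma')n}\int H(t)^\vartheta e^{\eps(b_0|t|-bt)}dt .
\]
Since $b>b_0$, H\"older's inequality shows that this is finite as soon as $\vartheta\sigma'>\sigma_1$ and $\eps(b_0+b_2)<\vartheta\delta_0$. The claim is proved.

We apply it to $\eta$ and to
\[
f_1=\chi(F(u)-F(R)),\qquad f_2=\chi'(u-R),\qquad f_3=\chi''(u-R).
\]
All four functions satisfy (\ref{past}). They satisfy the first condition in (\ref{hyp}) by (\ref{expx}), which for $f_1$ is interpolated with the $L^8$ bound given by (\ref{ext}). For $\eta$, the second condition holds with $\sigma=1/2$, by (\ref{half}). For $f_1$ it holds with some $\sigma>\nu_0$, by Lemma \ref{le:five} and Lemma \ref{le:res}(iv). For $f_2$ and $f_3$ it holds with any $\sigma$.\\

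\noindent{\em Step 3: The case $T=\infty$.} Note that $\nu_0\ge3$, and put $s_1=\nu_0^2-1/16$. For a small fixed $\eps>0$, we evaluate $A$ along the path
\[
\xi=\xi_0+i\eps,\qquad\tau=\Gamma(\xi)-s,\qquad0\le s\le s_1 .
\]
On this path $-\im\tau/\eps\in(b_1,b_2)$ and $\nu=\sqrt{\nu_0^2-s}+O(\eps)$. By Step 2, the function
\[
B(s):=-A[f_1]-2\nu A[f_2]-A[f_3]
\]
is holomorphic in a neighborhood of $[0,s_1]$. Formula (\ref{G}) now reads
\[
(i\partial_t+\Delta)\eta=-\chi W-f_1+2\partial_yf_2-f_3 .
\]
For $s$ near $s_1$ we have $\re\nu<1/3$, so the integral $A[\eta]$ also converges absolutely. Integration by parts gives
\begin{equation}\label{id}
B(s)=\sum_{l=\pm1,\pm3}A_l(s)\quad\text{for $s$ near }s_1 .
\end{equation}

For $l\ne j$, Lemma \ref{le:res}(ii) gives $\re(d_l-\nu)>0$ on $[0,s_1]$ if $\eps$ is small. So $A_l$ is holomorphic near $[0,s_1]$.

By Lemma \ref{le:res}(i) and (ii), $d_j-\nu=s\,g(\xi,s)$, where $g$ is holomorphic and $g(\xi_0,s)>0$ on $[0,s_1]$. For small $\eps$ we thus have $\re g\ge c>0$. Hence $A_j$ is analytic on $(0,s_1]$, and (\ref{id}) extends to this interval. Substituting $y=y'/s$ in (\ref{Aj}), we deduce from Lemma \ref{le:Q}(ii) and dominated convergence that
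\[
\lim_{s\searrow0}s^{1/2}A_j(s)=\frac{c_j}{4k}\,a_{n_j}(\zeta_1)\,a_{3-n_j}(\zeta_2)\Big(\frac{\pi}{g(\xi,0)}\Big)^{1/2}\ne0,
\]
where $\zeta_1,\zeta_2$ are taken at $s=0$. All other terms in (\ref{id}) stay bounded as $s\searrow0$, which is a contradiction. So (\ref{contra}) is false, and the theorem follows from (\ref{crit}). \qed\\

We finally pass from the critical power to almost critical powers.\\

\noindent\textbf{Proof of Theorem \ref{thm2}.} Suppose that the statement is false. Then there exist $q_n\nearrow2$ and $k_n\to k$ in $[k_1,k_2]$ such that the solutions $u_n$ given by Lemma \ref{le:ex} do not scatter. They are global, because $q_n<2$. The functions $u_n(t_0)$ are bounded in $\Sigma$, so we may assume that they converge in $L^2$. Note that
\begin{equation}\label{pw}
|r^q-r^2|\le C(2-q)(r+r^3)\quad\text{for }r\ge0,\ 3/2\le q\le2 .
\end{equation}
By Lemma \ref{le:ex} and $L^2$ stability, $u_n$ converges in $L^2$, locally uniformly on $(-\infty,t_0]$, to an odd two-soliton $u$ of the cubic equation. We have just proved that
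\[
N:=\|u\|_{L^4([t_0,\infty)\times\R^2)}<\infty .
\]

Let $w_n$ and $w$ be the transforms (\ref{pc}) of $u_n$ and $u$ on $[-1,0)$. Then $w_n(-1)$ is bounded in $H^1$ and converges to $w(-1)$ in $L^2$. Moreover $\|w\|_{L^4_{s,z}}=N$, so $w$ is bounded in $H^1$. Put $V_n=|s|^{q_n-2}|w_n|^{q_n}$. A change of variables and (\ref{crit}) give
\[
\|V_n\|_{L^2([-1,0)\times\R^2)}=\big\||u_n|^{q_n}\big\|_{L^2([t_0,\infty)\times\R^2)}=\infty .
\]
So there exists $s_n<0$ such that $\|V_n\|_{L^2(D_n)}=N^2+1$, where $D_n=[-1,s_n]\times\R^2$. Since $|\nabla(V_nw_n)|\le3V_n|\nabla w_n|$, the Strichartz estimates bound $w_n$ in $H^1$ on $[-1,s_n]$, uniformly in $n$.

Now $|s|^{q_n-2}\to1$ in $L^2(-1,0)$. Together with (\ref{pw}), this yields $\|V_n-|w_n|^2\|_{L^2(D_n)}\to0$. By $L^2$ stability, $\|w_n-w\|_{L^4(D_n)}\to0$. Therefore
\[
N^2+1=\|V_n\|_{L^2(D_n)}\le\|w\|_{L^4(D_n)}^2+o(1)\le N^2+o(1),
\]
which is impossible. Theorem \ref{thm2} is proved. \qed

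\end{document}
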